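\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}

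\begin{document}

\title[Katsylo's conjecture in large dimension]
{Covariant operators and Katsylo's conjecture for semisimple groups in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Katsylo's conjecture for all but finitely many representations of every split
semisimple group $G$ in characteristic zero: two generically free representations of the
same sufficiently large dimension are equivariantly birational. Consequently, with finitely
many exceptions for each $G$, a generically free linear quotient $V/G$ is rational as soon
as it is stably rational. In particular, the moduli spaces of complex surfaces in $\PP^3$ and
of complex threefolds in $\PP^4$ are rational in every sufficiently large degree, and so is
the moduli space of hypersurfaces in $\PP^n$ of every sufficiently large degree prime to
$n+1$. The proof constructs, on each large irreducible representation, a rational covariant
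whose fibres are linear spaces of large dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $F$ be a field of characteristic zero and $G$ a linear algebraic group over $F$. A
representation $V$ of $G$ is \emph{generically free} if the points of a dense open subset
have trivial stabilizer. We write $V/G$ for any variety with function field $F(V)^G$, and
$X\simeq Y$ if the $G$-varieties $X$ and $Y$ are equivariantly birational. The action on
$\Aff^m$ is always trivial. If $V$ and $W$ are generically free, the no-name lemma gives
\[
  V\times\Aff^{\dim W}\simeq V\times W\simeq W\times\Aff^{\dim V}.
\]
Thus the stable birational type of $V/G$ depends only on $G$. We say that $BG$ is
\emph{stably rational} if these quotients are stably rational. The question is whether the
affine factors can be cancelled.

\begin{problem}[Katsylo]\label{prob}
Are two generically free representations of $G$ of the same dimension equivariantly
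birational?
\end{problem}

Katsylo \cite{Kat92} conjectured that they are. Reichstein and Youssin \cite{RY} found
counterexamples among finite abelian groups, which leave the case of connected semisimple
groups open. For these groups the difficulty lies in the infinitely many irreducible
representations, which have no summand to which the no-name lemma could be applied.

Even the rationality of the individual quotients has had to be studied family by family.
For binary forms it is due to Katsylo \cite{Kat84,Kat85} and Bogomolov--Katsylo \cite{BK}.
For ternary forms, Shepherd-Barron \cite{SB} treated degrees $d\equiv1\pmod4$ and large
degrees $d\equiv1\pmod9$, Katsylo \cite{Kat89} treated large multiples of $3$, and B\"ohning
and Graf von Bothmer \cite{BB} completed the proof for all large $d$; see also \cite{BBK}.
For classical groups and $G_2$, Bogomolov, B\"ohning and Graf von Bothmer \cite{BBB}
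bounded the number of variables that have to be adjoined to make $F(V)^G$ rational. We know
of no earlier rationality theorem for the moduli of hypersurfaces in $\PP^n$, for a fixed
$n\ge3$, that covers infinitely many degrees.

We answer Problem~\ref{prob} affirmatively for every split semisimple group, apart from
finitely many representations. Semisimple groups are assumed to be connected.

\begin{theorem}\label{thm:main}
Let $G$ be a split semisimple group over a field of characteristic zero, and let $V_0$ be a
generically free representation of $G$. Every generically free representation $V$ of
sufficiently large dimension satisfies
\[
  V\simeq V_0\times\Aff^{\dim V-\dim V_0}.
\]
In particular, generically free representations of the same sufficiently large dimension are
equivariantly birational. If $BG$ is stably rational, then $V/G$ is rational for all but
finitely many generically free representations $V$, up to isomorphism.
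\end{theorem}

Over $\CC$ the last assertion applies to the following groups and their products:
$\SL_n$, $\mathrm{Sp}_{2n}$, $\mathrm{SO}_n$ ($n\ge3$) and $G_2$ \cite{CTS,BBB};
$\mathrm{Spin}_n$ for $3\le n\le14$ \cite{RS}; and $\PGL_n$ for $n$ dividing $420$
\cite{For79,For80,BLB,Sch}. Its best known instance concerns the moduli space
$\mathcal M_{n,d}$ of hypersurfaces of degree $d$ in $\PP^n$, which is the quotient of the
projective space of forms by $\PGL_{n+1}$.

\begin{corollary}\label{cor:hyp}
For every $n$ there is $d_0(n)$ with the following property. If $d\ge d_0(n)$ and
$g=\gcd(d,n+1)$, then $\mathcal M_{n,d}$ is rational if and only if $B(\SL_{n+1}/\mu_g)$
is stably rational. In particular, for $d\ge d_0(n)$ the space $\mathcal M_{n,d}$ is rational
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item over $\mathbb Q$, if $d$ is prime to $n+1$;
\item over $\CC$, if $n\in\{2,3,4,6\}$;
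\item over $\CC$, if $n+1$ divides both $d$ and $420$.
\end{enumerate}
\end{corollary}

Both results come from the next theorem, which splits a large affine factor off an
irreducible representation.

\begin{theorem}\label{thm:split}
Let $G$ be split semisimple and simply connected, and let $m_0\ge0$. For all but finitely
many irreducible representations $V$ of $G$ there are an irreducible representation $U$ and an
integer $m\ge m_0$ such that
\[
  V\simeq U\times\Aff^m\qquad\text{and}\qquad\PP(V)\simeq\PP(U)\times\Aff^m .
\]
\end{theorem}

We use the double bundle method of Bogomolov and Katsylo \cite{BK}, in the form applied to
plane curves in \cite{Kat89,BBK}. One looks for a submodule $\cS\subset\Hom(U,V^*)$ of
dimension exactly $\dim U-1$. For $f\in V$ the linear equations $\langle f,Tu\rangle=0$,
$T\in\cS$, should then determine a point $[u]\in\PP(U)$, and the covariant $f\mapsto[u]$ has
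linear fibres. Two things must be proved: that the equations are nondegenerate, and that a
submodule of the required dimension exists. For the first, we put into $\cS$ a large space of
multiplication operators. These are injective, so the non-injective members of $\cS$ have
large codimension. The other members are differential operators of small order, whose
kernels are too small to make up for this codimension. For the second, we adjust
$\dim\cS$ at every scale by iterated differences of Weyl's dimension polynomial.

\subsection*{What remains open}
We do not settle Problem~\ref{prob} in small dimension. The thresholds produced by the proof
are very large and we have not computed them. In particular, we make no claim about quartic
surfaces or quintic threefolds. We also prove no new case of the stable rationality of $BG$.

\subsection*{Organization}
Section~\ref{sec:linear} gives the nondegeneracy criterion. Section~\ref{sec:operators}
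constructs the differential operators and bounds their kernels. Section~\ref{sec:identity}
solves the equation $\dim\cS=\dim U-1$. The results stated above are proved in
Section~\ref{sec:mainproof}, and Section~\ref{sec:examples} checks the criterion in two
small cases.

\section{Linear fibrations from spaces of operators}\label{sec:linear}

From now on $G$ is split semisimple. All the maps we construct are defined over $F$;
dimensions and birationality are checked over an algebraic closure. We write $\PP(U)$ for
the space of lines in $U$. We use the no-name lemma in the following form
\cite{BK}, \cite[\S3]{CTS}: \emph{if a reductive group acts generically freely on an
irreducible variety $X$, then every linearized vector bundle of rank $r$ on $X$ is
equivariantly isomorphic to $X\times\Aff^r$ over an invariant dense open subset.}

\begin{lemma}\label{lem:criterion}
Let $U,W$ be representations of $G$, and let $\cS\subset\Hom(U,W)$ be a submodule with
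$\dim\cS=\dim U-1$. Suppose that
\[
  Y=\{(u,T)\in(U\setminus0)\times(\cS\setminus0): Tu=0\}
\]
has dimension less than $\dim\cS$. Then the spaces $(\cS u)^\perp\subset W^*$ form a
linearized vector bundle $\cE$ of rank $\dim W-\dim U+1$ over an invariant dense open subset
of $\PP(U)$, and the projection $\cE\to W^*$ is birational.
\end{lemma}

\begin{proof}
Let $U_j\subset U\setminus0$ be the locally closed set where $\{T\in\cS:Tu=0\}$ has dimension
$j$. Put
\[
  Z=\{(f,u)\in W^*\times(U\setminus0): f(\cS u)=0\},
\]
and let $Z_j$ be the part of $Z$ over $U_j$. The fibres of $Z_j\to U_j$ have dimension
$\dim W-\dim\cS+j$. If $j\ge1$ and $U_j$ is nonempty, then $\dim U_j+j\le\dim Y$, and hence
$\dim Z_j<\dim W$. So the fibre of $Z$ over a general $f\in W^*$ is contained in $Z_0$.

Every fibre of $Z\to W^*$ is a nonzero linear subspace of $U$ with its origin removed,
because $\dim\cS<\dim U$. It follows that the open set $U_0$ is nonempty and that $Z_0$
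dominates $W^*$. Now $Z_0$ is a vector bundle over $U_0$ of total dimension $\dim W+1$. The
general fibre of $Z\to W^*$ is therefore a punctured line. Dividing by the scaling of $u$
gives the bundle $\cE$ and a generically bijective map $\cE\to W^*$. In characteristic zero
such a map is birational.
\end{proof}

The next lemma supplies the two estimates needed to bound $\dim Y$. Fix a split maximal torus
and a Borel subgroup $B$ containing it. The \emph{height} of a weight is its pairing with the
sum of the positive coroots.

\begin{lemma}\label{lem:estimates}
Let $\cS=\bigoplus_cH_c\subset\Hom(U,W)$ be a sum of irreducible submodules with distinct
highest weights, and let $T_c\in H_c$ be a highest weight vector.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item If every nonzero element of some $H_c$ is injective, then the non-injective elements
of $\cS$ form a set of dimension at most $\dim\cS-\dim H_c$.
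\item Let $0\ne T\in\cS$. Among the summands in which $T$ has a nonzero component there is
one, $H_c$, whose highest weight has maximal height and for which
$\dim\ker T\le\dim\ker T_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The non-injective elements form a closed cone that meets the linear subspace $H_c$ only
at the origin.

(b) Choose a strictly dominant cocharacter $\gamma$ which takes distinct values on the highest
weights and preserves the strict inequalities between their heights. A small rational
perturbation of the sum of the positive coroots, with denominators cleared, will do. For
general $g\in G$, each nonzero component of $gT$ has a nonzero coefficient at its highest
weight vector. The limit of $\gamma(z)[gT]$ in $\PP(\cS)$ as $z\to\infty$ is then $[T_c]$,
where $c$ is the component whose highest weight has the largest value under $\gamma$. The
dimension of the kernel is constant on orbits and upper semicontinuous.
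\end{proof}

\section{The covariant operators}\label{sec:operators}

In this section and the next, $G$ is simply connected, with Lie algebra $\fg$, positive roots
$\Phi^+$, simple roots $\Delta$ and fundamental weights $\omega_\beta$. We write a weight as
$\lambda=\sum_{\beta\in\Delta}\lambda_\beta\omega_\beta$. For dominant $\lambda$, let
$V_\lambda$ be the irreducible representation of highest weight $\lambda$, and write
$V_\lambda^*=V_{\lambda^*}$. Its dimension is the value of Weyl's polynomial
\begin{equation}\label{eq:weyl}
  D(\lambda)=\prod_{\alpha\in\Phi^+}
  \frac{\langle\lambda+\rho,\alpha^\vee\rangle}{\langle\rho,\alpha^\vee\rangle},
  \qquad\rho=\sum_{\beta\in\Delta}\omega_\beta .
\end{equation}
By the Borel--Weil theorem, $V_\lambda$ is the space of sections of a globally generated line
bundle on $G/B$. Multiplication of sections makes $\bigoplus_\lambda V_\lambda$ a graded
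domain, on which $\fg$ acts by derivations.

For a nonempty set $\Sigma\subset\Delta$ put
\[
  \omega_\Sigma=\sum_{\beta\in\Sigma}\omega_\beta,\qquad
  \kappa_\Sigma=\omega_\Sigma+\omega_\Sigma^* .
\]
Let $X_\Sigma\subset\PP(V_{\omega_\Sigma}^*)$ be the closed orbit. It is a quotient of $G/B$,
and the elements of $V_{\omega_\Sigma}$ cut out its hyperplane sections. The action of $G$
embeds each cotangent space of $X_\Sigma$ in $\fg^*$.

\begin{definition}
An element $A$ of order $r\ge1$ of the enveloping algebra $\cU(\fg)$ is \emph{nondegenerate on}
$X_\Sigma$ if its symbol $\sigma\in\Sym^r\fg$, viewed as a polynomial on $\fg^*$, is nonzero at
some cotangent vector of $X_\Sigma$.
\end{definition}

\begin{lemma}\label{lem:kernel}
Let $A$ be nondegenerate on $X_\Sigma$, of order $r$. There is a constant $C$ such that
\[
  \dim\ker(A\mid V_\mu)\le\frac{C\,D(\mu)}{\min_{\beta\in\Sigma}\mu_\beta}
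\]
for every dominant $\mu$ with $\mu_\beta\ge r$ for all $\beta\in\Sigma$.
\end{lemma}

\begin{proof}
Put $\omega=\omega_\Sigma$. Write the symbol of $A$ as a sum of products $y_1\cdots y_r$ with
$y_i\in\fg$. For $\ell\in V_\omega$, let $\sigma[\ell]\in V_{r\omega}$ be the corresponding sum
of products $(y_1\ell)\cdots(y_r\ell)$. If $\ell$ vanishes at $x\in X_\Sigma$, then in a local
trivialization $\sigma[\ell](x)=\pm\sigma(d\ell_x)$. Every cotangent vector has the form
$d\ell_x$. Hence $\sigma[\ell](x)$ does not vanish identically on the irreducible variety
$\{(x,\ell):\ell(x)=0\}$. We may therefore fix $\ell$ so that the common zeros of $\ell$ and
$\sigma[\ell]$ have codimension at least two in $X_\Sigma$, and so also in $G/B$.

Let $0\ne u\in\ell^rV_{\mu-r\omega}$, and write $u=\ell^sv$ with $s\ge r$ and $v$ not
divisible by $\ell$. The Leibniz rule gives
\[
  Au\equiv s(s-1)\cdots(s-r+1)\,\ell^{s-r}\sigma[\ell]\,v\pmod{\ell^{s-r+1}}.
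\]
If $Au=0$, then $\ell$ divides $\sigma[\ell]v$. In that case $v/\ell$ is regular in
codimension one, hence regular, a contradiction. So $A$ is injective on
$\ell^rV_{\mu-r\omega}$, and its kernel has dimension at most $D(\mu)-D(\mu-r\omega)$.

Finally, if $\langle\omega,\alpha^\vee\rangle>0$, then
$\langle\mu,\alpha^\vee\rangle\ge\min_{\beta\in\Sigma}\mu_\beta$. Comparing the factors of
\eqref{eq:weyl} gives $D(\mu-r\omega)/D(\mu)\ge1-C/\min_{\beta\in\Sigma}\mu_\beta$.
\end{proof}

We need nondegenerate elements that are highest weight vectors for the adjoint action.

\begin{lemma}\label{lem:elements}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item Let $\beta\in\Delta$, and let $\theta$ be the highest root of the simple factor to which
$\beta$ belongs. The root vector $e_\theta$ is a highest weight vector, and it is nondegenerate
on $X_{\{\beta\}}$.
\item For every nonempty $\Sigma$ there is a highest weight vector $A_\Sigma\in\cU(\fg)$ of
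weight $\kappa_\Sigma$ which is nondegenerate on $X_\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The simple factor acts nontrivially on $X_{\{\beta\}}$, so $e_\theta$ defines a nonzero
vector field.

(b) Put $\omega=\omega_\Sigma$, and let $v\in V_\omega$ and $v'\in V_\omega^*$ be highest
weight vectors. Let $r$ be the least integer for which the multilinear form
\[
  (y_1,\dots,y_r)\longmapsto\langle v',y_1\cdots y_rv\rangle
\]
on $\fg$ is nonzero. It exists by irreducibility, and $r\ge1$ because
$\omega+\omega^*\ne0$. By minimality the form is symmetric, and it vanishes when one argument
lies in the stabilizer $\mathfrak p$ of the line $[v]$. Thus
$\sigma(y)=\langle v',y^rv\rangle$ is a nonzero polynomial on $\fg/\mathfrak p$. As a
polynomial on $\fg$, it is a highest weight vector of weight $\omega+\omega^*$.

Identify $\fg^*$ with $\fg$ by the Killing form. The lowest weight line of $V_\omega^*$ is a
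point of $X_\Sigma$ whose stabilizer is the parabolic subalgebra opposite to $\mathfrak p$.
The cotangent space at this point is the nilradical of that subalgebra. It is a complement to
$\mathfrak p$, so $\sigma$ does not vanish on it. Take for $A_\Sigma$ the image of $\sigma$
under the equivariant symmetrization map $\Sym^r\fg\to\cU(\fg)$.
\end{proof}

\section{Proof of the dimension identity}\label{sec:identity}

Given a large dominant weight $\lambda$, we shall write $\lambda=\mu+\nu$ and express
$D(\mu)-1$ as a sum of numbers $D(\nu+i\theta+j\kappa_\Sigma)$ over distinct pairs $(i,j)$.

First consider any highest root $\theta$ of a simple factor and any nonempty
$\Sigma\subset\Delta$. Put $\kappa=\kappa_\Sigma$ and
\[
  \Phi_1=\{\alpha\in\Phi^+:\langle\theta,\alpha^\vee\rangle>0\},\qquad
  \Phi_2=\{\alpha\in\Phi^+:\langle\theta,\alpha^\vee\rangle=0<\langle\kappa,\alpha^\vee\rangle\},
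\]
and let $a=|\Phi_1|\ge1$ and $b=|\Phi_2|$. For a dominant weight $\nu$ with $\nu_\beta=0$
outside $\Sigma$, consider the polynomial
\[
  P(i,j)=D(\nu+i\theta+j\kappa).
\]
Its factors indexed by roots outside $\Phi_1\cup\Phi_2$ are equal to $1$, and those indexed by
$\Phi_2$ do not involve $i$. We take differences of $P$ using Prouhet's partition by the parity
of binary digit sums \cite{Pro}, so that no point is used twice.

\begin{definition}
Let $1\le k\le a+b$, and put $k'=\min(k,a)$ and $k''=k-k'$. For integers $h\ge1$ and $x\ge0$,
the \emph{switch of type $(k,h)$ at $x$} is the set
\[
  S=\{(x+hu,v):0\le u<2^{k'},\ 0\le v<2^{k''}\}\subset\ZZ^2 .
\]
Let $S^+$ consist of the points for which the total number of binary digits $1$ in $u$ and $v$
is congruent to $k$ modulo $2$, and let $S^-=S\setminus S^+$. The \emph{gain} of $S$ is
$\sum_{S^+}P-\sum_{S^-}P$.
\end{definition}

The gain is the iterated difference of $P$ with steps $h,2h,\dots,2^{k'-1}h$ in the first
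variable and $1,2,\dots,2^{k''-1}$ in the second. By the mean value theorem it equals
\begin{equation}\label{eq:gain}
  2^{\binom{k'}2+\binom{k''}2}\,h^{k'}\,(\partial_i^{k'}\partial_j^{k''}P)(\xi)
\end{equation}
for some $\xi$ in the convex hull of $S$. In particular, the gain of a switch of type
$(a+b,1)$ is a positive integer $w=w(\theta,\Sigma)$ which depends on neither $x$ nor $\nu$.

There are finitely many pairs $(\theta,\Sigma)$, and $D$ has rational coefficients. We can
therefore fix a positive integer $q$, depending only on $G$, such that for all weights
$\eta,\eta'$ and all $(\theta,\Sigma)$
\begin{equation}\label{eq:q}
  q\eta'\text{ lies in the root lattice},\qquad
  D(\eta+q\eta')\equiv D(\eta)\pmod{w(\theta,\Sigma)}.
\end{equation}
Put $N=|\Phi^+|$ and $\varepsilon=1/(20N^2)$.

Now let $\lambda$ be dominant, let $d=\lambda_{\beta_0}$ be its largest coordinate, and let
$\theta$ be the highest root of the simple factor containing $\beta_0$. We assume that $d$ is
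large. The constants implicit in $O$ and $\asymp$ depend only on $G$, and $o$ refers to
$d\to\infty$, uniformly in $\lambda$. For a real number $t$ with $2\le t\le d$, define a weight
$\nu$ and real numbers $Q,M,R$ by
\begin{equation}\label{eq:parameters}
  \nu_\beta=q\Bigl\lfloor\frac{\lambda_\beta}{qt}\Bigr\rfloor,\qquad
  Q=\frac{D(\lambda)}{D(\nu)},\qquad
  M=\frac{d^{1-\varepsilon}}{Q},\qquad
  R=\frac{D(\nu+M\theta)}{D(\nu)} .
\end{equation}

\begin{lemma}\label{lem:t}
One can choose $t\in[d^{3\varepsilon},d]$ so that
\[
  d^{2\varepsilon}\le Q/R=o(M)\qquad\text{and}\qquad M=o(d/t).
\]
\end{lemma}

\begin{proof}
We have $\nu_\beta+1\asymp1+\lambda_\beta/t$. By \eqref{eq:weyl}, doubling $t$ changes each of
$Q,M,R$ by a bounded factor, and
\[
  t/2\le Q=O(t^N),\qquad 1\le R=O\bigl((1+M)^N\bigr).
\]
The lower bound for $Q$ comes from the factor indexed by $\beta_0$. It gives
$M\le2d^{1-\varepsilon}/t=o(d/t)$.

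Let $t$ be the first term of the sequence $d^{3\varepsilon},2d^{3\varepsilon},
4d^{3\varepsilon},\dots$ for which $Q/R\ge d^{2\varepsilon}$. Such a term occurs before $d$,
because $t\ge2d^{1-\varepsilon}$ implies $M\le1$, $R=O(1)$ and $Q\ge d^{1-\varepsilon}$. If it
is the initial term, then $Q/R\le Q=O(d^{3N\varepsilon})$. Otherwise comparison with the
preceding term gives $Q/R=O(d^{2\varepsilon})$. In both cases $Q/R=O(d^{3N\varepsilon})$, so
\[
  d^{1-\varepsilon}=QM=O\bigl(d^{3N\varepsilon}(1+M)^{N+1}\bigr).
\]
Since $(1-\varepsilon-3N\varepsilon)/(N+1)>3N\varepsilon$, we obtain $Q/R=o(M)$.
\end{proof}

Fix this value of $t$, and put
\[
  \mu=\lambda-\nu,\qquad\Sigma=\{\beta:\nu_\beta\ne0\},\qquad
  J=\Bigl\lfloor\frac{Q}{Rd^{\varepsilon}}\Bigr\rfloor .
\]
Both $M$ and $d/t$ tend to infinity, so $\beta_0\in\Sigma$. From now on $P,a,b,w$ refer to these
$\theta,\Sigma,\nu$. Lemma~\ref{lem:t} gives
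\begin{equation}\label{eq:J}
  J\to\infty,\qquad J\log d=o(M),\qquad d/t=o(JRM),
\end{equation}
the last because $JRM\asymp d^{1-2\varepsilon}$ and $d/t\le d^{1-3\varepsilon}$.

Let $f_1\le\dots\le f_a$ be the numbers $\langle\nu+M\theta+\rho,\alpha^\vee\rangle$ for
$\alpha\in\Phi_1$, and let $f_{a+1}\le\dots\le f_{a+b}$ be those for $\alpha\in\Phi_2$. Put
$p_k=f_{k+1}\cdots f_{a+b}$ for $0\le k\le a+b$. In the region $M/8\le i\le M$, $0\le j\le2^b$,
every factor of $P(i,j)$ is comparable to its value at $(M,0)$. The derivatives of $P$ are
positive combinations of products of these factors, so in this region
\begin{equation}\label{eq:size}
  P\asymp p_0\asymp P(M,0)=R\,D(\nu),\qquad
  \partial_i^{k'}\partial_j^{k''}P\asymp p_k .
\end{equation}

\begin{lemma}\label{lem:bridge}
For $1\le k\le a+b$ we have $p_{k-1}=o(JM^{k'}p_k)$.
\end{lemma}

\begin{proof}
We must show that $f_k=o(JM^{k'})$. This is clear if $f_k\le6M$, since $J\to\infty$ and
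$k'\ge1$. Suppose that $f_k>6M$. The numbers $f_{k'},\dots,f_a$ then all exceed $6M$. For
$k\le a$ this follows from their ordering, and for $k>a$ it follows from
$f_a\ge\langle\nu,\theta^\vee\rangle\ge d/t-q$.

Now
\[
  R=\prod_{\alpha\in\Phi_1}
  \frac{\langle\nu+M\theta+\rho,\alpha^\vee\rangle}{\langle\nu+\rho,\alpha^\vee\rangle},
  \qquad\langle\theta,\alpha^\vee\rangle\le3 .
\]
Every quotient in this product is at most $1+3M$, and it is at most $2$ when its numerator
exceeds $6M$. Hence $R=O(M^{k'-1})$. Since $f_k=O(d/t)$, the last estimate in \eqref{eq:J}
gives $f_k=o(JRM)=o(JM^{k'})$.
\end{proof}

\begin{proposition}\label{prop:identity}
For large $d$ there are sets of integer points
\[
  I'\subset[0,3M/8]\times[0,2^b),\qquad I''\subset(M/2,M]\times\{0\},
\]
with $(0,0)\in I'$, such that
\[
  \sum_{I'\cup I''}P=D(\mu)-1\qquad\text{and}\qquad\sum_{I'}P=o(D(\lambda)).
\]
\end{proposition}

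\begin{proof}
\emph{Step 1: a family of switches.}
Let $H$ be the largest number of the form $2^sq$, $s\ge0$, with $2^aH\le M/8$. Then
$H\asymp M$. Make a list of types which begins with $(a+b,1)$ and continues, for
$k=a+b,a+b-1,\dots,1$ in turn, with
\[
  (k,q),\ (k,2q),\ (k,4q),\ \dots,\ (k,H).
\]
The list has $O(\log d)$ entries. For each entry choose $J$ switches of that type, at integers
$x\in[M/8,M/4]$, so that all the chosen switches are disjoint. They can be chosen one at a
time, because the previous choices exclude only $O(J\log d)=o(M)$ values of $x$. All of them lie
in $[M/8,3M/8]\times[0,2^b)$.

The switches of the first entry have gain $w$. For all the others $q$ divides $h$, so their
gains are multiples of $w$ by \eqref{eq:q}. By \eqref{eq:gain} and \eqref{eq:size}, a switch of
type $(k,h)$ has positive gain $\asymp h^{k'}p_k$.

For large $d$, the gain of any switch after the first entry is at most the sum of the $J$ gains
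of the preceding entry. When $k$ does not change, this holds because the gains have bounded
ratio and $J\to\infty$. In passing from $(k,H)$ to $(k-1,q)$ it is Lemma~\ref{lem:bridge}. By
induction along the list, every multiple of $w$ between $0$ and the total gain is the sum of
the gains of some subfamily. The case $k=1$ of Lemma~\ref{lem:bridge} shows that the total gain
exceeds $wP(M,0)$.

\emph{Step 2: an approximate solution.}
Put $E=D(\mu)-1$. Since $\mu_\beta\ge\lambda_\beta/2$ for all $\beta$, we have
$E\asymp D(\lambda)$. Call $(q,0),(2q,0),\dots,((w-1)q,0)$ the \emph{reserved} points. They
lie to the left of all the switches. At each of them $P\le P(M,0)$, and $P\equiv D(0)=1\pmod w$
by \eqref{eq:q}. The sum of $P$ over $(0,0)$, the reserved points and all the switches is
\begin{equation}\label{eq:small}
  O\bigl(J\log d\cdot R\,D(\nu)\bigr)=O\bigl(d^{-\varepsilon}\log d\cdot D(\lambda)\bigr)
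  =o(D(\lambda)).
\end{equation}
The same estimate holds for $P(M,0)$. On the other hand
\[
  \sum_{M/2<i\le M}P(i,0)\asymp MR\,D(\nu)=\frac{MR}{Q}\,D(\lambda),
\]
and this exceeds $E$ by Lemma~\ref{lem:t}.

Start with the set consisting of $(0,0)$ and the halves $S^-$ of all the switches. Add the
points $(i,0)$ with $M/2<i\le M$ in increasing order, for as long as the sum of $P$ stays at
most $E-(w-1)P(M,0)$. Let $I''$ be the set of points added. By the two estimates above, the
process stops with
\[
  E-wP(M,0)<\sum P\le E-(w-1)P(M,0).
\]

\emph{Step 3: the exact solution.}
Add between $0$ and $w-1$ reserved points so that the sum becomes congruent to $E$ modulo $w$.
The remaining deficit is a multiple of $w$ between $0$ and $wP(M,0)$. By Step 1 it is the sum
of the gains of a subfamily of the switches. Replace $S^-$ by $S^+$ for each switch in this
subfamily. The sum is now $E$. Let $I'$ consist of the selected points outside $I''$. The
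required bound for $\sum_{I'}P$ follows from \eqref{eq:small}.
\end{proof}

\section{Proof of the main theorem}\label{sec:mainproof}

We need one more standard fact, and include its proof.

\begin{lemma}\label{lem:free}
Let $G$ be simply connected, and let $\mu$ be a dominant weight with $\mu_\beta\ge2\dim G+1$
for some $\beta$. Then the image $\overline G$ of $G$ in $\PGL(V_\mu)$ acts generically freely
on $\PP(V_\mu)$.
\end{lemma}

\begin{proof}
Put $n=\dim G+1$. It suffices to show that if $g\in G$ is not scalar on $V_\mu$, then its
eigenspaces have codimension at least $n$. Indeed, the pairs $(\bar g,[u])$ with
$\bar g\ne1$ and $\bar g[u]=[u]$ then form a set of dimension less than $\dim\PP(V_\mu)$.

Write $G=G_1\times G_2$, where $G_1$ is the simple factor containing $\beta$, and
correspondingly $V_\mu=V_1\otimes V_2$ and $g=(g_1,g_2)$. If $g_1$ is central, then $g_2$ is
not scalar on $V_2$, and the codimension is at least $\dim V_1>\mu_\beta\ge n$.

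Otherwise $g$ acts nontrivially on $X_{\{\beta\}}$. Choose $x_1,\dots,x_n\in G/B$ such that the
$2n$ points $x_i,gx_i$ have distinct images in $X_{\{\beta\}}$. Since $\mu_\beta\ge2n-1$, a
suitable product of $\mu_\beta$ elements of $V_{\omega_\beta}$ and one element of
$V_{\mu-\mu_\beta\omega_\beta}$ is nonzero at any prescribed one of these points and vanishes
at the others. So the points impose independent conditions on $V_\mu$. On an eigenspace of $g$
the value at $x_i$ determines the value at $gx_i$, and the codimension is again at least $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Write $V=V_\lambda^*$. After excluding finitely many $\lambda$, we may assume that the largest
coordinate $d$ is as large as we wish. Use the notation of Section~\ref{sec:identity}, and put
$U=V_\mu$. Let $v_\nu\in V_\nu$ be a highest weight vector. For $(i,j)\in I'\cup I''$ define
\[
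  T_{ij}\colon V_\mu\longrightarrow V_\lambda,\qquad
  T_{ij}(u)=v_\nu\cdot\bigl(e_\theta^{\,i}A_\Sigma^{\,j}u\bigr).
\]
We have $\mu_{\beta_0}\ge d/2$, and $\mu_\beta\ge\lambda_\beta/2\ge t/2$ for $\beta\in\Sigma$.
Multiplication by $v_\nu$ is injective, and the dimension of the kernel is subadditive under
composition. Lemmas~\ref{lem:kernel} and~\ref{lem:elements} therefore give
\begin{equation}\label{eq:kerT}
  \dim\ker T_{ij}=O\Bigl(\Bigl(\frac id+\frac jt\Bigr)D(\lambda)\Bigr)=o(D(\lambda)).
\end{equation}
Since $D(\mu)\asymp D(\lambda)$, it follows that $T_{ij}\ne0$. It is a highest weight vector of
weight $\nu+i\theta+j\kappa_\Sigma$, so it generates an irreducible submodule
$H_{ij}\subset\Hom(V_\mu,V_\lambda)$ of dimension $P(i,j)$. These weights are distinct: if $b=0$
then $j=0$, and if $b>0$ then $\theta$ and $\kappa_\Sigma$ are linearly independent. Put
\[
  \cS=\bigoplus_{I'\cup I''}H_{ij},\qquad\cS'=\bigoplus_{I'}H_{ij}.
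\]
By Proposition~\ref{prop:identity}, $\dim\cS=\dim U-1$ and $\dim\cS'=o(D(\lambda))$.

We now bound the set $Y$ of Lemma~\ref{lem:criterion}. By Lemma~\ref{lem:estimates}(b) and
\eqref{eq:kerT}, every nonzero $T\in\cS'$ has a kernel of dimension $o(D(\lambda))$. The part
of $Y$ over $\cS'$ thus has dimension $o(D(\lambda))$, which is less than $\dim\cS$.

Let $T\in\cS\setminus\cS'$. Since $M\to\infty$ and $j$ is bounded, every weight indexed by $I''$
has greater height than every weight indexed by $I'$. Lemma~\ref{lem:estimates}(b) then bounds
the kernel of $T$ by that of some $T_{i0}$ with $i\le M$. By \eqref{eq:kerT} and
\eqref{eq:parameters},
\[
  \dim\ker T=O\bigl(MD(\lambda)/d\bigr)=O\bigl(d^{-\varepsilon}D(\nu)\bigr).
\]
The summand $H_{00}$ consists of the multiplications by elements of $V_\nu$, and its nonzero
elements are injective. By Lemma~\ref{lem:estimates}(a), the part of $Y$ over
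$\cS\setminus\cS'$ has dimension at most
\[
  \dim\cS-D(\nu)+O\bigl(d^{-\varepsilon}D(\nu)\bigr)<\dim\cS .
\]

Lemma~\ref{lem:criterion} now gives a linearized vector bundle $\cE$ of rank $m+1$ over an open
subset of $\PP(U)$, where $m=D(\lambda)-D(\mu)$, with $V\simeq\cE$ and $\PP(V)\simeq\PP(\cE)$.
By \eqref{eq:weyl}, $D(\lambda)/D(\mu)\ge(d+1)/(\mu_{\beta_0}+1)$ and
$D(\mu)\ge\mu_{\beta_0}+1$. Hence $m\ge\nu_{\beta_0}$, which is at least $m_0$ for large $d$.

The same simple factors act trivially on $V_\lambda$ and on $V_\mu$, and the two representations
have the same central character by \eqref{eq:q}. So the kernel of
$G\to\overline G\subset\PGL(U)$ acts trivially on $\cE\otimes\cO(-1)$. By Lemma~\ref{lem:free}
and the no-name lemma, $\cE\cong\cO(1)^{\oplus(m+1)}$ over an invariant dense open subset of
$\PP(U)$. This gives $\PP(V)\simeq\PP(U)\times\Aff^m$. Taking the ratios of the last $m$
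coordinates to the first gives $V\simeq\cO(1)\times\Aff^m$. Finally, inversion identifies the
complements of the zero sections in $\cO(1)$ and $\cO(-1)$, and the latter complement is
$U\setminus0$. Thus $V\simeq U\times\Aff^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $m_0=\dim V_0$, and apply Theorem~\ref{thm:split} to the simply connected cover of $G$. If
the representation $V$ in that theorem factors through $G$, then so does $U$. Let $\mathcal F$
be the finite set of exceptional irreducible representations of $G$, including the trivial one.

Let $V$ be generically free with
$\dim V\ge\sum_{L\in\mathcal F}(\dim L)(\dim L+m_0)$. We claim that $V\simeq V'\times\Aff^m$ for
a generically free representation $V'$ and some $m\ge m_0$. If $V$ has an irreducible summand
outside $\mathcal F$, apply Theorem~\ref{thm:split} to that summand; the resulting $V'$ is
generically free because $V$ is. Otherwise some $L\in\mathcal F$ occurs at least $\dim L+m_0$
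times. Write $V=V'\oplus L^{m_0}$. The stabilizer of a general point of $V'$ fixes a basis of
$L$, so it acts trivially on $L^{m_0}$. It is therefore trivial, and the claim follows from the
no-name lemma.

Two more applications of the no-name lemma give
\[
  V\simeq V'\times\Aff^m\simeq V'\times V_0\times\Aff^{m-m_0}
  \simeq V_0\times\Aff^{\dim V-m_0}.
\]
If $V_0/G$ is stably rational, it follows that $V/G$ is rational once $\dim V$ is large enough.
A semisimple group has only finitely many representations of bounded dimension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
Let $V$ be the space of forms of degree $d$, and put $G=\SL_{n+1}/\mu_g$. For fixed $n$ only
finitely many such groups occur. By Lemma~\ref{lem:free}, $V$ is a generically free
representation of $G$ for large $d$. Take $U$ and $m\ge1$ as in Theorem~\ref{thm:split}. Then
$U$ is generically free for $G$, and $\PP(U)$ is generically free for $\PGL_{n+1}$.

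The quotient of $U\setminus0$ by the centre of $G$ is the complement of the zero section in a
$\PGL_{n+1}$-linearized line bundle on $\PP(U)$. By the no-name lemma, $U/G$ is birational to
$\PP(U)/G\times\Aff^1$. Hence $\mathcal M_{n,d}=\PP(V)/G$ is birational to
$(U\times\Aff^{m-1})/G$. This is the quotient of a generically free representation of dimension
$\dim V-1$, and the first assertion follows from Theorem~\ref{thm:main}.

In case (a), $G=\SL_{n+1}$, and $BG$ is stably rational over $\mathbb Q$: the quotient of the
space of square matrices by left multiplication is a line. In cases (b) and (c), $G$ is
$\SL_{n+1}$, or $\PGL_{n+1}$ with $n+1$ dividing $420$, or $\SL_4/\mu_2=\mathrm{SO}_6$. These
groups appear in the list following Theorem~\ref{thm:main}.
\end{proof}

\section{Numerical examples}\label{sec:examples}

The criterion can apply far below the range of Section~\ref{sec:identity}, whenever the
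dimensions happen to match. We illustrate it with operators of order at most one.

Let $G=\SL_2$, and let $R_s$ be the space of binary forms of degree $s$. Take $U=R_8$ and
$W=R_{10}$. Let $\cS$ be spanned by the multiplications by quadratic forms and the Jacobians
with quartic forms. Then
\[
  \dim\cS=3+5=8=\dim U-1 .
\]
The highest weight vectors are $x_0^2$ and $x_0^3\,\partial/\partial x_1$, and their kernels
have dimensions $0$ and $1$. Lemma~\ref{lem:estimates} gives $\dim Y\le8-3+1<8$. So $R_{10}$ is
equivariantly birational to a bundle of rank $3$ over $\PP(R_8)$. Since $\PGL_2$ acts
generically freely on $\PP(R_8)$, we obtain $R_{10}\simeq R_8\times\Aff^2$. The rationality of
the quotient of $R_{10}$ was first proved in \cite{BK}.

Now let $G=\SL_3$, and let $R_s$ be the space of ternary forms of degree $s$. Take $U=R_{15}$
and $W=R_{22}$. Let $\cS$ be generated by the highest weight vectors $x_0^7$ and
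$x_0^8\,\partial/\partial x_2$. Then
\[
  \dim\cS=36+99=135=\dim U-1 .
\]
The kernel of the second operator consists of the forms in $x_0,x_1$ and has dimension $16$.
Hence $\dim Y\le135-36+16<135$. The $276$-dimensional representation $R_{22}^*$ is therefore
equivariantly birational to a bundle of rank $141$ over $\PP(R_{15})$.

\section{Declaration on the use of artificial intelligence}

This paper, including its proofs, was produced by an AI language model. No argument in it
relies on a computer calculation.

\end{document}
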